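\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\begin{document}

\title[Inelastic hard spheres beyond the elastic limit]{Boltzmann model for inelastic hard spheres beyond the elastic limit: return to isotropy and the Ernst--Brito conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Ernst--Brito conjecture for freely cooling hard spheres in dimension three, for every constant restitution coefficient $e\in[4/5,1)$. The homogeneous cooling state is unique and attracts, at an algebraic rate, every solution whose initial datum lies in $L^1_3$ and in some $L^{p_0}$, $p_0>1$. The datum is subject to no symmetry or size condition, and the range of $e$ does not depend on it. The proof does not perturb the elastic equation. Its main step shows that anisotropy is destroyed faster than the gas cools.
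\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the large-time behavior of the Cauchy problem
\begin{equation}\label{be}
\partial_tf(t,v)=\Q(f,f)(t,v),\qquad f(0,v)=f_0(v),\qquad v\in\R^3,
\end{equation}
where $\Q$ is the Boltzmann operator for inelastic hard spheres.

\subsection{Collision mechanism}
Fix a restitution coefficient $e\in(0,1)$ and set
\[
\beta=\frac{1+e}2,\quad q=1-\beta,\quad p=1+q,\quad k=\frac q\beta,\quad \kappa=\frac p\beta,\quad \varepsilon=1-e^2=4\beta q .
\]
Two particles with velocities $v,v_*$, relative velocity $u=v-v_*$ and impact direction $n\in\mathbb S^2$ leave the collision with velocities
\[
v'=v-\beta(u\cdot n)n,\qquad v_*'=v_*+\beta(u\cdot n)n .
\]

\subsection{Weak form of the Boltzmann operator}
Brackets $\langle\cdot\rangle$ denote averages over the unit sphere. The operator is defined by
\begin{equation}\label{weak}
\begin{gathered}
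\int\Q(f,f)\psi\dd v=\frac12\iint f(v)f(v_*)A_\psi(v,v_*)\dd v\dd v_*,\\
A_\psi(v,v_*)=2\big\langle|u\cdot n|\,\big(\psi(v')+\psi(v_*')-\psi(v)-\psi(v_*)\big)\big\rangle_n .
\end{gathered}
\end{equation}
Equivalently, the pair collides at rate $|u|$, and $v'$, $v_*'$ are uniformly distributed on the spheres of radius $\beta|u|/2$ centered at $v-\beta u/2$ and $v_*+\beta u/2$. Mass and momentum are conserved, whereas $A_{|\cdot|^2}=-\varepsilon|u|^3/4$.

\subsection{Boltzmann model and main results}
Let $\mathcal X$ be the set of probability densities with zero momentum and finite third moment which belong to $L^{p_0}$ for some $p_0>1$.

\subsubsection{Rescaled variables}
To a solution of \eqref{be} we associate
\[
g(t,v)=t^{-3}f(t,v/t).
\]
A \emph{homogeneous cooling state} is a solution for which $g$ does not depend on time. It has the form $F_t(v)=t^3G(tv)$, where
\begin{equation}\label{profile}
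\Q(G,G)=\nabla\cdot(vG).
\end{equation}

\subsubsection{The intermediate asymptotic state}
All solutions of \eqref{be} collapse to a Dirac mass. Ernst and Brito \cite{EB} conjectured that they do so along one universal self-similar profile. For inelastic Maxwell molecules this was proved with the Fourier transform \cite{BCT,BiCT}. For viscoelastic spheres, whose collisions become elastic as the gas cools, Alonso and Lods \cite{AL} showed that the universal profile is a Maxwellian.

For hard spheres with constant $e$ the profile is not explicit and there is no $H$-theorem. Mischler and Mouhot \cite{MM1} constructed a radial solution of \eqref{profile} for every $e$, proved Haff's law $\E(t)\asymp t^{-2}$ for the energy $\E(t)=\int f|v|^2$, and conjectured uniqueness and stability. In \cite{MM2}, which is the closest earlier work, they proved both near the elastic limit. Their threshold on $e$ is constructive but is not computed. Their convergence result holds for data in $L^1_3$, under a further smallness condition on $1-e$ which depends on the datum. More recently, Alonso, Bagland, Ca\~nizo, Lods and Throm \cite{ABCLT} obtained uniqueness for a strongly inelastic one-dimensional model with a collision rate close to the Maxwellian one. These results for non-constant collision rates all perturb a solvable case.

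\subsubsection{Statement of the results}
\begin{theo}\label{main}
Let $4/5\le e<1$. Equation \eqref{profile} has exactly one solution $G\in\mathcal X$, and it is radially symmetric. For every $f_0\in\mathcal X$ there is $\delta>0$ such that, for every $n\ge0$,
\[
\|g(t)-G\|_{L^1_n}\le C_n\,t^{-\delta}\qquad\forall t\ge1 .
\]
\end{theo}

In the original variables this gives Haff's law with a universal constant.

\begin{cor}
For $4/5\le e<1$ and $f_0\in\mathcal X$,
\[
\|f(t)-F_t\|_{L^1}=O(t^{-\delta}),\qquad t^2\E(t)=\int G|v|^2\dd v+O(t^{-\delta}).
\]
\end{cor}

The conjecture for $e<4/5$ is not settled here; see Section \ref{sec:comments}.

The heart of the paper is an estimate of the anisotropy. Let $\bar f$ be the average of $f$ over rotations. For $h$ with zero mass and momentum, put
\[
\N(h)=\iint|v-w|^3h(v)h(w)\dd v\dd w .
\]

\begin{theo}\label{iso}
Let $4/5\le e<1$, $\theta=0.385$ and $\mu_e=\frac{1+e}7\big(2+\frac3{\log(1/e)}\big)$. For every $f_0\in\mathcal X$,
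\[
\N\big(f(t)-\bar f(t)\big)\le C\,t^{-2\theta\mu_e}\qquad\forall t\ge1 .
\]
\end{theo}

Cooling alone would give the exponent $3$. The function $\mu_e$ is increasing and $\mu_{4/5}>3.97$, so that $2\theta\mu_e>3.05$. Hence
\begin{equation}\label{isog}
\N\big(g(t)-\bar g(t)\big)=t^3\N\big(f(t)-\bar f(t)\big)\le Ct^{-1/20}.
\end{equation}

\subsection{Notations}
The spaces $L^1_n$ and $H^s_n$ carry the weight $(1+|v|)^n$. We write $x_\pm=\max(\pm x,0)$ and $m_1(f)=\int f|v|$. Radial functions are identified with functions of $|v|$. The mean of $|v-v_*|$ over $|v|=r$, $|v_*|=\alpha$ is
\[
\nu(r,\alpha)=\max(r,\alpha)+\frac{\min(r,\alpha)^2}{3\max(r,\alpha)} .
\]
Constants $C$ may depend on $e$ and $f_0$.

\subsection{Method of proof and plan of the paper}
Theorem \ref{iso} rests on two facts.

First, $\N(f-\bar f)$ is dissipated at a rate proportional to the \emph{least directional spread}
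\begin{equation}\label{defM}
M(t)=\min_{\omega\in\mathbb S^2,\ \ell\in\R}\ \int|v\cdot\omega-\ell|\,f(t,v)\dd v .
\end{equation}
By Galilean invariance one may put one collision partner at rest. The dissipation is then diagonal in Mellin variables, and it can be compared with a weighted norm of the one-dimensional marginals.

Second, $M(t)\ge\mu_e/t$ on average in time. This follows from the entropy balance and from an inequality showing that collisions refill a depleted direction.

The radial part of $f$ is then trapped between two cooling states of different ages, which approach each other. The linearized radial operator does not preserve order, but the negative part of its kernel is small enough to be absorbed by the motion of these barriers.

Several ideas have precedents. Contraction in a weak metric goes back to Tanaka \cite{Ta} for Maxwell molecules, and $\N$ is an energy distance of higher order in the sense of \cite{SR}. The inelastic entropy balance is in \cite{GPV}, and Alonso and Lods \cite{AL2} used it to bound the cooling rate. Comparison of integrated radial profiles is classical for diffusion equations, and was used for the Landau equation in \cite{GG}.

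Section \ref{sec:prelim} collects known bounds. Section \ref{sec:cond} proves Theorem \ref{main}, assuming Theorem \ref{iso} and a lower bound on the radial kernel. These are established in Sections \ref{sec:iso} and \ref{sec:kernel}. The estimates of the Mellin multipliers are in the Appendix. From now on $4/5\le e<1$, so that
\[
q\le1/10,\qquad k\le1/9,\qquad \beta/p^2\ge0.74 .
\]

\section{Preliminaries: elementary properties of the model}\label{sec:prelim}

We use the following results from \cite[Theorem 1.2]{MMR} and \cite[Theorems 1.1 and 1.3]{MM1}.

\begin{theo}\label{known}
Equation \eqref{profile} has a smooth radial solution $G\in\mathcal X$ with $G(v)\le C\exp(-c|v|)$.

For $f_0\in\mathcal X$, problem \eqref{be} has a unique solution in $C(\R_+;L^1_2)\cap L^\infty_{\rm loc}(\R_+;L^1_3)$. For $t\ge1$, $g(t)$ is bounded in $L^{p_0}$ and in every $L^1_n$. Moreover $g=g^S+g^R$, where $g^S\ge0$ is bounded in $H^2_2\subset L^\infty\cap W^{1,1}$ and $\|g^R(t)\|_{L^1}\le Ct^{-\lambda}$ for some $\lambda>0$.
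\end{theo}

We fix such a profile $G$. By Jensen's inequality, $\dot\E=-\frac\varepsilon8\iint ff_*|u|^3\le-\frac\varepsilon8(2\E)^{3/2}$. Therefore
\begin{equation}\label{haff}
m_1(f(t))\le\sqrt{\E(t)}\le\frac{4\sqrt2}{\varepsilon t}\qquad\forall t>0,
\end{equation}
and the same bound holds for $F_t$.

Let $h\in L^1_4$ have zero mass and momentum, and define
\[
U_h(\omega,\ell)=\int|v\cdot\omega-\ell|\,h(v)\dd v .
\]
We have $(-\Delta)^3|v|^3=96\pi\delta_0$ and $\langle|u\cdot\omega|^3\rangle_\omega=|u|^3/4$. On the line, $|x|$ and $|x|^3$ have Fourier transforms $-2\xi^{-2}$ and $12\xi^{-4}$ away from $0$. Plancherel's formula thus gives
\begin{equation}\label{radon}
\N(h)=96\pi\|h\|_{\dot H^{-3}}^2=12\Big\langle\int_\R U_h(\omega,\ell)^2\dd\ell\Big\rangle_\omega .
\end{equation}

\begin{lemme}\label{interp}
If $h$ has zero mass and momentum, $\N(h)\le1$ and $|\nabla\varphi|\le1+|v|^2$, then
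\[
\Big|\int\varphi h\Big|\le C\big(1+\|h\|_{L^1_4}\big)\N(h)^{1/13}.
\]
\end{lemme}

\begin{proof}
Assume $\varphi(0)=0$. Cut $\varphi$ off at radius $R\ge1$ and mollify it at scale $1/R$. This changes the integral by at most $C\|h\|_{L^1_4}/R$, and the new function has $\dot H^3$ norm at most $CR^{11/2}$. Take $R=\N(h)^{-1/13}$.
\end{proof}

\section{Long time behavior: conditional proof of Theorem \ref{main}}\label{sec:cond}

\subsection{The radial equation}
For $b>0$ let
\[
\psi_b(v)=(1-b/|v|)_+,\qquad W_f(b)=\int\psi_bf\dd v,\qquad \|X\|_*=\int_0^\infty|X(b)|\,b\dd b .
\]
For a probability density $f$, the function $W_f=W_{\bar f}$ is convex and nonincreasing, of class $C^1$ on $(0,\infty)$, and $W_f(0)=1$. Radial functions are represented by
\begin{equation}\label{repr}
\psi(v)=\psi(0)+\int_0^\infty(r\psi)''(b)\,\psi_b(v)\dd b,\qquad (r\psi)''=r\Delta\psi .
\end{equation}
Let $A_b(r,\alpha)$ be the mean of $A_{\psi_b}$ over $|v|=r$, $|v_*|=\alpha$. The next result is proved in Section \ref{sec:kernel}.

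\begin{propo}\label{kernel}
One has $\partial_r^2\big(rA_b(r,\alpha)\big)=-\nu(b,\alpha)\delta_{r=b}+K(r,b,\alpha)$, where $K$ is a function satisfying
\[
K(r,b,\alpha)\ge-c_e\,\frac{b\alpha}{r^2}\,\un_{\{b<r<b/\beta\}},\qquad c_e=\frac{4\,e^{3/2}}{9\sqrt3}.
\]
\end{propo}

Since $\int\psi_b\,b\dd b=|v|^2/6$ and $\Delta|u|^3=12|u|$, we have $\int Kb\dd b=(1-\varepsilon/2)\,r\nu(r,\alpha)$. Consequently
\begin{equation}\label{columns}
\int_0^\infty K_-\,b\dd b\le r\alpha,\qquad\int_0^\infty K_+\,b\dd b\le r\big(\nu(r,\alpha)+\alpha\big).
\end{equation}
Let $f_1,f_2\in L^1_3$ be radial probability densities and $X=W_{f_1}-W_{f_2}$. By \eqref{repr},
\begin{equation}\label{diff}
\int\big(\Q(f_1,f_1)-\Q(f_2,f_2)\big)\psi_b\dd v=-\tilde\nu(b)X(b)+\int_0^\infty\tilde K(r,b)X(r)\dd r,
\end{equation}
where a tilde denotes the average in $\alpha=|v_*|$ against $(f_1+f_2)/2$.

Now let $f$ solve \eqref{be}, and put $h=f-\bar f$ and $W=W_{f(t)}$. Terms linear in $h$ vanish against radial test functions, so
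\begin{equation}\label{eqW}
\partial_tW=\int\Q(\bar f,\bar f)\psi_b\dd v+S,\qquad S(t,b)=\int\Q(h,h)\psi_b\dd v .
\end{equation}
By \eqref{repr}, $\|S\|_*$ is the supremum of $\int\Q(h,h)\psi$ over radial $\psi$ with $|\Delta\psi|\le1$. Such functions have a bounded Hessian, so $|\nabla_vA_\psi|\le C|u|^2$. We rescale and apply Lemma \ref{interp} and \eqref{isog}. With $\delta_1=1/260$, this gives
\begin{equation}\label{source}
\|S(t)\|_*\le Ct^{-3-\delta_1}\qquad\forall t\ge1 .
\end{equation}

\subsection{Moving barriers}
Let $t_0\ge1$ and $0<\eta<1$. Define two ages $\tau_1<\tau_2$ by
\[
\dot\tau_1=1-a\tau_1,\quad\dot\tau_2=1+a\tau_2,\quad a=\frac38\Big(\frac1{\tau_1}-\frac1{\tau_2}\Big),\quad\tau_1(t_0)=\eta t_0,\quad\tau_2(t_0)=\frac{t_0}\eta .
\]
Then $5/8\le\dot\tau_1\le1\le\dot\tau_2$, so $\tau_1\le t\le\tau_2$. The ratio $\xi=\tau_1/\tau_2$ satisfies $\dot\xi=\xi(1-\xi)/(4\tau_1)\ge\xi(1-\xi)/(4t)$. Therefore
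\begin{equation}\label{ratio}
\xi(t)^{-1}-1\le\eta^{-2}(t_0/t)^{1/4}.
\end{equation}
The barriers are $B_i(t,b)=W_G(\tau_ib)$, and $B_2\le B_1$. We set
\[
X_1=W-B_1,\quad X_2=B_2-W,\quad Z_i=(X_i)_+,\quad \mathcal Z=\|Z_1\|_*+\|Z_2\|_* .
\]

\begin{lemme}\label{barrier}
For $t\ge t_0$, $\ \dot{\mathcal Z}\le C_e\mathcal Z/\tau_1+\|S\|_*$, where $C_e$ depends only on $e$.
\end{lemme}

\begin{proof}
Let $D=-b\,\partial_bW$ and $D_i=-b\,\partial_bB_i$. Since $F_\tau$ solves \eqref{be}, formulas \eqref{diff} and \eqref{eqW} give
\[
\partial_tX_i=-\tilde\nu X_i+\int\tilde KX_i\dd r-aD_i\pm S,
\]
with averages taken against $(\bar f+F_{\tau_i})/2$. By \eqref{haff}, the first moment of this density is at most $\mathsf m=4\sqrt2/(\varepsilon\tau_1)$.

Introduce the functions
\[
(\Phi_1,L_1)=\big(B_1,\max(W,B_2)\big),\quad(\Phi_2,L_2)=\big(\min(W,B_1),B_2\big),\quad Y_i=(\Phi_i-L_i)_+ .
\]
Then $(X_i)_-\le Y_i+Z_{3-i}$. We integrate the equation for $X_i$ against $\un_{\{X_i>0\}}\,b\dd b$ and use \eqref{columns}:
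\begin{equation}\label{excess}
\frac{\mathrm d}{\mathrm dt}\|Z_i\|_*\le\mathsf m\mathcal Z+\int_{\{X_i>0\}}\Big(\int\widetilde{K_-}\,Y_i\dd r-aD_i+|S|\Big)b\dd b .
\end{equation}

Fix $b$ with $X_i(b)>0$. Both $\Phi_i$ and $L_i$ are nonincreasing, and $L_i$ is convex. Moreover $\Phi_i(b)\le L_i(b)$ and $\Phi_i(r)\le B_1(r)=B_2(\xi r)\le L_i(\xi r)$. Hence, for $r>b$,
\[
Y_i(r)\le L_i\big(\max(b,\xi r)\big)-L_i(r)\le(1-\xi)\,r\,|L_i'(b)| .
\]
Proposition \ref{kernel} and $\log(1/\beta)\le k$ now yield
\[
\int\widetilde{K_-}\,Y_i\dd r\le c_e\,\mathsf m\,k\,(1-\xi)\,b|L_i'(b)|\le a\,b|L_i'(b)|,
\]
because $4\sqrt2\,c_ek/\varepsilon=4\sqrt2\,c_e/(1+e)^2<3/8$.

For $i=2$ we have $b|L_2'(b)|=D_2$, which cancels in \eqref{excess}. For $i=1$ we have $b|L_1'(b)|=D$, and
\[
\int_{\{X_1>0\}}(D-D_1)\,b\dd b=-\int b^2\,\partial_bZ_1\dd b=2\|Z_1\|_* .
\]
The sets $\{X_i>0\}$ are disjoint and $a\le1/\tau_1$, so the lemma follows.
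\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{First step: the initial excess.} Let $w=W_{g(t_0)}$. Both $w$ and $W_G$ are at most $C_nb^{-n}$ for every $n$, uniformly in $t_0$. By convexity they are at most $1-\frac12\min(1,b/L)$ for some $L$. Since $1-\psi_b\le\min(1,b/|v|)$, Theorem \ref{known} also gives
\[
1-w(b)\le C_1b+Ct_0^{-\lambda},\qquad1-W_G(b)\le C_1b .
\]
Let $\eta\le1/(2C_1L)$. Then $w(b)\le W_G(\eta b)$ for $b\le1/(2C_1\eta)$, and $W_G(b/\eta)\le w(b)+Ct_0^{-\lambda}$ for $b\le1/(2C_1)$. For larger $b$ we use the decay of $w$ and $W_G$. We obtain
\[
t_0^2\,\mathcal Z(t_0)\le C_n\big(\eta^n+t_0^{-\lambda}\big)\qquad\forall n .
\]

\emph{Second step: convergence of the radial part.} Take $t=\eta^{-12}t_0$. By \eqref{ratio}, $\xi(t)^{-1}\le1+\eta$. Since $\dot\tau_1\ge5/8$, we have $\int_{t_0}^t\mathrm ds/\tau_1\le21\log(1/\eta)$. Lemma \ref{barrier} and \eqref{source} then give, for some $N=N(e)$,
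\[
t^2\mathcal Z(t)\le C_n\,\eta^{-N}\big(\eta^n+t_0^{-\lambda}+t_0^{-\delta_1}\big).
\]
Choose $n=N+1$ and $t_0=\eta^{-n/\min(\lambda,\delta_1)}$. The function $W_{F_t}$ lies between the barriers, and $\|B_1-B_2\|_*=C(\tau_1^{-2}-\tau_2^{-2})$. Thus
\[
\|W_{g(t)}-W_G\|_*\le t^2\big(\mathcal Z(t)+\|B_1-B_2\|_*\big)\le C\eta .
\]
As $t$ is a fixed negative power of $\eta$, this is a bound $Ct^{-\delta_2}$ with $\delta_2>0$.

\emph{Third step: strong convergence.} Let $\varphi$ be $1$-Lipschitz, and write
\[
\int\varphi(g-G)=\int\varphi(g-\bar g)+\int\bar\varphi(g-G).
\]
The first term is $O(t^{-\delta_1})$ by Lemma \ref{interp}. In the second we mollify $\bar\varphi$ at scale $\sigma$ and use \eqref{repr}, which gives the bound $C(\sigma+\sigma^{-1}t^{-\delta_2})$. Hence $|\int\varphi(g-G)|\le Ct^{-\delta_3}$ for some $\delta_3>0$.

Let $\chi_\sigma$ be a mollifier. By duality, $\|(g-G)*\chi_\sigma\|_{L^1}\le C\sigma^{-1}t^{-\delta_3}$. By Theorem \ref{known}, $\|g-g*\chi_\sigma\|_{L^1}\le C(\sigma+t^{-\lambda})$. The same bound holds for $G$, by applying that theorem to $F_{1+t}$. Optimizing in $\sigma$ gives an algebraic rate in $L^1$, and interpolation with the moment bounds gives it in $L^1_n$.

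Finally, let $G_1\in\mathcal X$ solve \eqref{profile}. The solution $(1+t)^3G_1((1+t)v)$ has rescaled limit $G_1$, so $G_1=G$.
\end{proof}

\section{Return to isotropy: proof of Theorem \ref{iso}}\label{sec:iso}

\subsection{Lower bound on the directional spread}
Let $\mathsf d(t)=\iint ff_*|u|$ be the mean collision rate.

\begin{lemme}\label{entropy}
For $t\ge1$, $\ \log(1/e)\int_1^t\mathsf d(s)\dd s\ge3\log t-C$.
\end{lemme}

\begin{proof}
At fixed $n$, the map $(v,v_*)\mapsto(v',v_*')$ has Jacobian of modulus $e$ and multiplies $|u\cdot n|$ by $e$. Hence $\iint2\langle|u\cdot n|f'f_*'\rangle_n=\mathsf d/e^2$, where $f'=f(v')$ and $f_*'=f(v_*')$. Using $\log x\le e^2x-1+2\log(1/e)$, we find
\[
\frac{\mathrm d}{\mathrm dt}\int f\log f=\iint ff_*\Big\langle|u\cdot n|\log\frac{f'f_*'}{ff_*}\Big\rangle_n\le\mathsf d\log\frac1e .
\]
To justify this, test the equation with $\log(1+f/\sigma)$, which the $L^{p_0}$ and moment bounds allow. The additional terms are $O\big(q^{-2}\int(1+|v|)\min(f,\sigma)\big)$ and vanish as $\sigma\to0$.

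A Gaussian minimizes $\int f\log f$ at given energy. So $\int f\log f\ge-\frac32\log\E-C\ge3\log t-C$ by \eqref{haff}.
\end{proof}

\begin{lemme}\label{spread}
The function $M$ in \eqref{defM} is positive and locally Lipschitz, and
\[
\frac{\mathrm d}{\mathrm dt}\log M\ge\frac{\mathsf d}2-\frac{7M}{4\beta}\qquad\text{for a.e. }t .
\]
\end{lemme}

\begin{proof}
Fix $(\omega,\ell)$. Let $x=v\cdot\omega-\ell$, $x_*=v_*\cdot\omega-\ell$ and $\psi(v)=|x|$. We claim that
\begin{equation}\label{ridge}
\beta A_\psi\ge\tfrac12\big(\beta|u|-|x|-|x_*|\big)_+^2-2(xx_*)_- .
\end{equation}
After the collision, $x'$ and $x_*'$ are uniform on intervals of half-length $R=\beta|u|/2$, whose centers add up to $x+x_*$. The mean of $|\cdot|$ on $[c-R,c+R]$ is $|c|+(R-|c|)_+^2/(2R)$, which is convex in $c$. Hence
\[
\beta A_\psi\ge\tfrac12\big(\beta|u|-|x+x_*|\big)_+^2-\beta|u|\big(|x|+|x_*|-|x+x_*|\big).
\]
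If $xx_*\ge0$, this is \eqref{ridge}. If $xx_*<0$ and $\beta|u|\ge|x+x_*|$, the right side equals $\frac12(\beta|u|-|x|-|x_*|)^2-2|xx_*|$. In the remaining case it equals $-2\beta|u|\min(|x|,|x_*|)\ge-2|xx_*|$, and the positive part in \eqref{ridge} vanishes. This proves the claim.

The minimum in \eqref{defM} is attained, locally in time, in a fixed compact set. It is positive because $f$ does not charge planes. It is thus Lipschitz, and for a.e.\ $t$ its derivative is $\frac12\iint ff_*A_\psi$ at a minimizing pair $(\omega,\ell)$. There we have
\[
\iint ff_*(xx_*)_-=2\int x_+f\int x_-f\le\frac{M^2}2 .
\]
Jensen's inequality and $z_+^2\ge2zM-M^2$ give
\[
\beta\dot M\ge\tfrac14(\beta\mathsf d-2M)_+^2-\tfrac12M^2\ge\tfrac12\beta\,\mathsf d\,M-\tfrac74M^2 .\qedhere
\]
\end{proof}

We integrate this inequality and use Lemma \ref{entropy}, together with $M\le m_1(f)\le C/t$. This yields
\begin{equation}\label{intM}
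\int_1^tM(s)\dd s\ge\mu_e\log t-C .
\end{equation}

\subsection{Dissipation against a fixed partner}
For $h$ with zero mass and momentum, put
\[
\phi=|\cdot|^3*h,\qquad\mathcal B_{v_*}(h)=\int A_\phi(v,v_*)\,h(v)\dd v .
\]

\begin{propo}\label{dissip}
Let $h\in L^1_4$ have zero mass, momentum and energy. For every $v_*\in\R^3$,
\[
\mathcal B_{v_*}(h)\le-12\,\theta\,\Big\langle\int_\R|v_*\cdot\omega-\ell|\,U_h(\omega,\ell)^2\dd\ell\Big\rangle_\omega .
\]
\end{propo}

\begin{proof}
The assumptions are invariant under translation, so we may take $v_*=0$. Both sides are then rotation-invariant quadratic forms, continuous on $L^1_4$. It is therefore enough to consider $h=h_0(r)Y(v/r)$, where $r=|v|$, $h_0\in C_c^\infty(0,\infty)$, and $Y$ is a real spherical harmonic of degree $l$ with $\langle Y^2\rangle=1$. The function
\[
\mathfrak m(z)=\int r^zY\,h\dd v
\]
is entire and decays rapidly in vertical strips.

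\emph{The left side.} We have $(-\Delta)^3(r^zY)=c_l(z)r^{z-6}Y$, where
\[
c_l(z)=-\prod_{j=0}^2(z-2j-l)(z-2j+l+1).
\]
Mellin inversion gives
\begin{equation}\label{mellin}
\phi(v)-\phi(0)-v\cdot\nabla\phi(0)=\frac{24}{2\pi i}\int_{\re z=3/2}\frac{\mathfrak m(3-z)}{c_l(z)}\,r^zY\dd z .
\end{equation}
Indeed, both sides solve $(-\Delta)^3\phi=96\pi h$ for $r>0$, and both are $O(r^{3/2})$ at $0$ and at infinity. Their difference is $Y$ times a combination of integer powers of $r$, so it vanishes.

When $v_*=0$ and $|v|=1$, the variable $\rho^2=|v'|^2$ is uniform on $[q^2,1]$, and $v\cdot v'=(\rho^2+q)/p$. Also $v_*'=\beta(v\cdot n)n$. By the Funk--Hecke formula, $A_{r^zY}(v,0)=\lambda_l(z)r^{z+1}Y$ with $\lambda_l=\gamma_l^{(1)}+\gamma_l^{(2)}-1$ and
\begin{equation}\label{gains}
\gamma_l^{(1)}(z)=\frac2{1-q^2}\int_q^1\rho^{z+1}P_l\Big(\frac{\rho^2+q}{p\rho}\Big)\dd\rho,\qquad\gamma_l^{(2)}(z)=2\beta^z\int_0^1x^{z+1}P_l(x)\dd x .
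\end{equation}
Here $P_l$ is the Legendre polynomial. Affine functions are collision invariants, so \eqref{mellin} gives
\[
\mathcal B_0(h)=\frac{24}{2\pi i}\int_{\re z=3/2}\frac{\lambda_l(z)}{c_l(z)}\,\mathfrak m(3-z)\,\mathfrak m(z+1)\dd z .
\]

We move the contour to $\re z=1$. The only zero of $c_l$ met is a simple zero at $z=1$, for $l\le2$.
\begin{itemize}
\item For $l=0$ it is cancelled by $\mathfrak m(2)=0$, since $h$ has zero energy.
\item For $l=1$ it is cancelled by $\lambda_1(1)=0$, which expresses conservation of momentum.
\item For $l=2$ we have $c_2'(1)=120$, and half the residue contributes $\lambda_2(1)\mathfrak m(2)^2/10$. This is nonpositive, because $\gamma_2^{(1)}(1)\le\frac2{3(1-q^2)}$ and $\gamma_2^{(2)}(1)\le\frac4{15}$.
\end{itemize}
Therefore
\begin{equation}\label{left}
\mathcal B_0(h)\le24\int_\R\re\frac{\lambda_l(1+iy)}{c_l(1+iy)}\,|\mathfrak m(2+iy)|^2\,\frac{\mathrm dy}{2\pi}.
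\end{equation}

\emph{The right side.} For $\ell>0$ we have $U_h=2\int(v\cdot\omega-\ell)_+h\dd v$. With $J_l=\int_0^1x^{2+iy}P_l(x)\dd x$, the Funk--Hecke formula gives
\[
\int_0^\infty\ell^{iy}U_h(\omega,\ell)\dd\ell=\frac{J_l\,\mathfrak m(2+iy)}{(1+iy)(2+iy)}\,Y(\omega).
\]
Since $U_h(-\omega,-\ell)=U_h(\omega,\ell)$, Plancherel's formula yields
\begin{equation}\label{right}
\Big\langle\int_\R|\ell|\,U_h^2\dd\ell\Big\rangle_\omega=2\int_\R\frac{|J_l|^2\,|\mathfrak m(2+iy)|^2}{(1+y^2)(4+y^2)}\,\frac{\mathrm dy}{2\pi}.
\end{equation}

In view of \eqref{left} and \eqref{right}, it remains to check that, for all $l\ge0$ and $y\ne0$,
\begin{equation}\label{symbol}
\mathcal R_l:=-\re\big[\lambda_l(1+iy)\,\Upsilon_l\big]\ge\theta,\qquad\Upsilon_l:=\frac{(1+y^2)(4+y^2)}{|J_l|^2\,c_l(1+iy)} .
\end{equation}
This is done in the Appendix.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iso}]
The function $h=f-\bar f$ has zero mass, momentum and energy. The spherical means of $\phi=|\cdot|^3*h$ vanish, so $\phi$ is orthogonal to the radial functions $\partial_t\bar f$ and $\Q(\bar f,\bar f)$. Thus
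\[
\frac12\frac{\mathrm d}{\mathrm dt}\N(h)=\int\phi\,\big(\Q(f,f)-\Q(\bar f,\bar f)\big)\dd v=\int\frac{f+\bar f}2(v_*)\,\mathcal B_{v_*}(h)\dd v_* .
\]
The integral of $|v_*\cdot\omega-\ell|$ against $f$ is at least $M$. The same holds for $\bar f$, which is an average of rotations of $f$. Proposition \ref{dissip} and \eqref{radon} therefore give
\[
\frac{\mathrm d}{\mathrm dt}\N(h)\le-2\theta M\,\N(h),
\]
and \eqref{intM} concludes the proof.
\end{proof}

\section{The radial kernel: proof of Proposition \ref{kernel}}\label{sec:kernel}

\subsection{Computation of the kernel}
Let $|v|=r$ and $|v_*|=\alpha$, with uniformly distributed directions. At fixed $n$, the components $x=v\cdot n$ and $x_*=v_*\cdot n$ are uniform on $[-r,r]$ and $[-\alpha,\alpha]$. The rate of collisions with $|v'|>\rho$, multiplied by $r\alpha$, is therefore
\[
V(r,\alpha,\rho)=\frac12\int_{-\alpha}^\alpha\int_{-r}^r|x-x_*|\,\un_{\{r^2-x^2+(qx+\beta x_*)^2>\rho^2\}}\dd x\dd x_* .
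\]
Put $V_0=V(r,\alpha,0)=r\alpha\,\nu(r,\alpha)$. Since $\psi_b=b\int_b^\infty\un_{\{|v|>\rho\}}\rho^{-2}\dd\rho$,
\begin{equation}\label{Ab}
r\alpha A_b=b\int_b^\infty\big(V(r,\alpha,\rho)+V(\alpha,r,\rho)\big)\frac{\mathrm d\rho}{\rho^2}-V_0\,\big(\psi_b(r)+\psi_b(\alpha)\big).
\end{equation}
We use the notation
\begin{align*}
m&=\sqrt{\alpha^2+\kappa(r^2-\rho^2)},&\rho_\pm&=|qr\pm\beta\alpha|,&I_1&=(\rho_-,\rho_+),\\
\hat m&=\sqrt{r^2+\kappa(\alpha^2-\rho^2)},&\hat\rho_\pm&=|q\alpha\pm\beta r|,&I_2&=(\hat\rho_-,\hat\rho_+).
\end{align*}
Let $T_1=\{\rho>\max(r,\rho_+):m^2>0\}$ if $pr>q\alpha$, and $T_1=\emptyset$ otherwise. Define $T_2$ by exchanging $r$ and $\alpha$.

Taking $|v'|$ and $|v'-v|$ as new variables, one finds that $-\beta^2\rho^{-1}\partial_\rho V$ is the length of
\[
\big[\,|r-\rho|,\ r+\rho\,\big]\cap\big[\,|\alpha-m|/\kappa,\ (\alpha+m)/\kappa\,\big].
\]
The endpoints change order at $\rho=\rho_\pm$. Integration in $\rho$ gives:
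\begin{itemize}
\item for $\rho<\rho_-$: $\ V=V_0-2\beta^{-2}\,\un_{\{\beta\alpha>qr\}}\int_0^\rho\sigma\min(r,\sigma)\dd\sigma$;
\item on $I_1$:
\[
V=\frac{m^3+\alpha^3}{3p^2}+\frac{\alpha(r^2-\rho^2)}{2\beta p}+\frac{(\rho-r)|\rho-r|(r+2\rho)}{6\beta^2}-\frac{|r-\alpha|^3}6;
\]
\item for $\rho_+<\rho<r$: $\ V=\dfrac{2\alpha^3}{3p^2}+\dfrac{\alpha(r^2-\rho^2)}{\beta p}$;
\item on $T_1$: $\ V=2m^3/(3p^2)$, and $V=0$ for larger $\rho$.
\end{itemize}
Both $V$ and $\partial_\rho V$ are continuous, so $V$ is $C^1$ across the interfaces. We may thus differentiate \eqref{Ab} twice in $r$, piece by piece. Using $\partial_r^2V_0=2\min(r,\alpha)$, we obtain the decomposition in Proposition \ref{kernel} with $K=b\Lambda/\alpha$, where
\begin{equation}\label{Lambda}
\Lambda=\int_b^\infty(\Gamma_1+\Gamma_2)\frac{\mathrm d\rho}{\rho^2}-\frac{2\alpha\,\partial_r\nu}r\,\un_{\{b<r\}}
\end{equation}
and
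\begin{align*}
\Gamma_1&=2r(1+\beta^{-2})\un_{(r,\rho_+)}+\frac{2q^2\alpha}{\beta p}\un_{(\rho_+,r)}+\Big(\frac{k^2}p(\beta\alpha-qr)+\Pi\Big)\un_{I_1}+\frac{2(m^2+\kappa r^2)}{\beta p\,m}\un_{T_1},\\
\Gamma_2&=2\alpha\un_{(\alpha,\hat\rho_+)}+\Big(\frac4{p^2}-2\Big)r\,\un_{(\hat\rho_+,\alpha)}+\Sigma\,\un_{I_2}+\frac{2(\hat m^2+r^2)}{p^2\,\hat m}\un_{T_2},\\
\Pi&=\frac{(m-pr)(m-r/\beta)}{\beta p\,m},\qquad\Sigma=\frac{(\hat m+r)^2}{p^2\,\hat m}-r-\alpha .
\end{align*}
An interval with reversed endpoints is empty. The function $\Lambda$ is homogeneous of degree $0$ in $(r,b,\alpha)$, and we must prove that
\begin{equation}\label{goal}
\Lambda\ge-c_e(\alpha/r)^2\,\un_{\{\beta r<b<r\}} .
\end{equation}

\subsection{Estimates of the individual terms}
\emph{The term $\Pi$.} On $I_1$ we have $m\le m_0:=pr+q\alpha$ and $m_0^2-m^2\le\kappa\rho^2$. The term $\Pi$ is negative only when $pr<m<r/\beta$. In that range,
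\[
m-pr\le\min(q\alpha,q^2m),\qquad r/\beta-m\le\min\Big(\frac{q^2r}\beta,\ k\rho_-+\frac{\rho^2}{2\beta r}\Big).
\]
Since $|I_1|\le2qr$, we get
\begin{equation}\label{Pi}
\Pi_-\le\frac{\min(r,\alpha)}{100},\qquad\int_{I_1}\Pi_-\frac{\mathrm d\rho}{\rho^2}\le\frac{2kq^2}{\beta p}\le\frac1{100}.
\end{equation}

\emph{The term $\Sigma$.} If $r\ge\alpha$, then $\Sigma\ge4r/p^2-r-\alpha\ge0$. Let $r\le\alpha$. On $I_2$ we have $p\alpha-qr\le\hat m\le\hat m_0:=p\alpha+qr$ and $\hat m_0^2-\hat m^2\le\kappa\rho^2$. The value of $\Sigma$ at $\hat m_0$ is $(r+\alpha)(\beta r-q\alpha)/\hat m_0\ge\beta r-q\alpha$, and $\partial_{\hat m}\Sigma\le1$. Hence
\begin{equation}\label{Sigma}
\Sigma\ge-(q\alpha-\beta r)_+-\min\Big(2qr,\frac{\rho^2}{2\beta\alpha}\Big).
\end{equation}
Integrated against $\rho^{-2}$ over $I_2$, the first term costs $(2\beta r/\hat\rho_+)\un_{\{r<k\alpha\}}\le1$. The second costs at most $k$.

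\emph{The terms on $T_1$ and $T_2$.} Their integrals against $\rho^{-2}$ are
\[
\mathsf T_1=\frac2{p^2}\int_0^{m_*}\frac{m^2+\kappa r^2}{\rho^3}\dd m,\qquad\mathsf T_2=\frac2{p^2\kappa}\int_0^{\hat m_*}\frac{\hat m^2+r^2}{\rho^3}\dd\hat m,
\]
where $m_*=\min\big(\alpha,(pr-q\alpha)_+\big)$ and $\hat m_*=\min\big(r,(p\alpha-qr)_+\big)$. A primitive of $\rho^{-3}$ in $m$ is $m/\big((r^2+\alpha^2/\kappa)\rho\big)$, and likewise in $\hat m$. Dropping $\hat m^2$ and using $\kappa+1=2/\beta$, we find
\begin{equation}\label{T2}
\mathsf T_2\ge\frac{\beta r^3}{p^2\alpha^3}\quad(r\le\alpha),\qquad\mathsf T_2\ge\frac1{p^2}\Big(\frac\alpha{\hat\rho_+}-q\Big)_+\quad(r\ge\alpha).
\end{equation}

For $r\le\alpha$ put $x=r/\rho_+$. Dropping $m^2$ gives
\begin{equation}\label{T1a}
\mathsf T_1\ge\frac2\beta\,\frac{x^2(x-q)}{1-2qx+x^2}\ge\frac1\beta\Big(x-\frac{1-x}\beta\Big).
\end{equation}
In the last inequality, multiplying the difference by $\beta(1-2qx+x^2)$ leaves $(1-x)^2\big(x+(1-x)/\beta\big)\ge0$.

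For $r=1\ge\alpha$ put $z=(\alpha^2-m^2)/\kappa\in[0,1]$. Since $\partial_m(m/\rho)=\rho^{-1}+m^2/(\kappa\rho^3)$,
\[
\mathsf T_1=\frac2{\beta p}\Big(\alpha-\int_0^\alpha\frac{z\dd m}{(1+z)^{3/2}}\Big).
\]
The integrand is concave in $z$, and $z$ has mean $2\alpha^2/(3\kappa)$. By the inequalities of Jensen and Bernoulli,
\begin{equation}\label{T1b}
\mathsf T_1\ge\frac{2\alpha}{\beta p}-\frac{4\alpha^3}{3(p^2+\beta p\alpha^2)}.
\end{equation}

\subsection{Conclusion of the proof}
\emph{Case $r\le\alpha=1$.} Here $r\le\hat\rho_+\le\rho_+$, $\beta\alpha\ge qr$ and $2\alpha\partial_r\nu/r=4/3$. We show that $\Lambda\ge0$.

Assume first that $b\ge r$. We have $\Gamma_1+\Gamma_2\ge0$ for $\rho>\rho_+$. By \eqref{Pi} and \eqref{Sigma},
\[
\Gamma_1+\Gamma_2\ge3.7\,r-(q-\beta r)_+\un_{I_2}\qquad\text{on }(r,\rho_+).
\]
This settles the cases $r\ge q/4$ and $b\ge\hat\rho_+$. Otherwise $b<\hat\rho_+\le\rho_+/7$, and
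\[
\Lambda\ge3.7\,r\Big(\frac1{\hat\rho_+}-\frac1{\rho_+}\Big)-\frac{2r}{\hat\rho_+}\ge0 .
\]

Assume next that $b<r$. The first term of $\Gamma_1$ contributes $2(1+\beta^{-2})(1-x)$, where $1-x\ge0.9(1-r)$. With \eqref{T1a}, this term and $\mathsf T_1$ add up to at least $1+2(1-x)$. Hence
\[
\Lambda\ge1+1.8(1-r)+0.74\,r^3-\tfrac43-0.01-\tfrac19-\un_{\{r<1/9\}} .
\]
The right side is positive. For $r<1/9$ use $1.8(1-r)\ge1.6$, and otherwise use $2-2r+r^3\ge0.9$.

\emph{Case $\alpha<r=1$.} Here $\alpha\le\rho_+\le\hat\rho_+\le1$, $\Gamma_2\ge0$ and $2\alpha\partial_r\nu/r=2\alpha-\frac23\alpha^3$. If $b\ge1$, only the terms on $T_1$ and $T_2$ remain, and $\Lambda\ge0$. Let $b<1$.

The term $k^2(\beta\alpha-q)\un_{I_1}/p$ contributes at least $-2q^2\alpha/(\beta p\rho_+)$, and contributes nothing if $b\ge\rho_+$. The term on $(\rho_+,1)$ contributes
\[
\frac{2q^2\alpha}{\beta p}\Big(\frac1{\max(b,\rho_+)}-1\Big).
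\]
We add \eqref{T1b} and the last term of \eqref{Lambda}. Using $\beta p=1-q^2$ and $p^2+\beta p\alpha^2\ge2-(e-\alpha^2)$, we get
\begin{equation}\label{caseB}
\Lambda\ge-\tfrac23\alpha^3(e-\alpha^2)_++\int_b^\infty\big(\Gamma_2-\Pi_-\un_{I_1}\big)\frac{\mathrm d\rho}{\rho^2}.
\end{equation}
The first term is at least $-c_e\alpha^2$.

If $b<\alpha$, then by \eqref{T2} the contribution of $\Gamma_2$ is at least
\[
2\Big(1-\frac\alpha{\hat\rho_+}\Big)+\frac1{p^2}\Big(\frac\alpha{\hat\rho_+}-q\Big)_+\ge\frac\beta{p^2}>c_e+0.01,
\]
so $\Lambda\ge0$.

If $b\ge\alpha$, the integrand in \eqref{caseB} is nonnegative, and $\Gamma_2-\Pi_-\un_{I_1}\ge1.99\,\alpha$ on $(\alpha,\hat\rho_+)$. This proves \eqref{goal} for $b>\beta$. For $\alpha\le b\le\beta$, recall that $\hat\rho_+=\beta+q\alpha$. Then
\[
\Lambda\ge1.99\,q\alpha^2+\frac{(\alpha-q)_+}{p^2}-\frac23\alpha^3(1-\alpha^2).
\]
The first term dominates the last one if $\alpha\le2q$. The second does if $\alpha>2q$, because $\alpha^2(1-\alpha^2)\le1/4$. This completes the proof of \eqref{goal}. \qed

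\section{Comments and perspectives}\label{sec:comments}

\subsection{The range of restitution coefficients}
The essential use of $e\ge4/5$ is the inequality $2\theta\mu_e>3$. Neither constant is optimal: $\theta$ is limited by a crude treatment of the harmonics of degree $l\ge4$, and Lemma \ref{entropy} is asymptotically sharp only as $e\to1$. However, $\mu_e$ stays bounded as $e\to0$, with limit $2/7$, so improving $\theta$ alone cannot reach all $e$. The present argument says nothing about anisotropic solutions for $e<4/5$.

\subsection{Rate of convergence}
Shifting a cooling state in time produces an error of order $1/t$, so the exponent in Theorem \ref{main} cannot exceed $1$ in general. We have not tried to optimize it. The exponent in Theorem \ref{iso} is of order $1/(1-e)$. Thus, in the norm \eqref{radon}, a weakly inelastic gas forgets its anisotropy much faster than it forgets such a time shift.

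\appendix
\section{Estimates of the Mellin multipliers}

We prove \eqref{symbol}. By symmetry we may take $y>0$. Write $s=iy$ and $\pi_n=\re\frac1{n+s}=\frac n{n^2+y^2}$. The gains \eqref{gains} are evaluated at $z=1+s$, so that $\gamma_l^{(2)}=2\beta^{1+s}J_l$. The classical formula for the moments of $P_l$ gives
\[
J_0=\frac1{3+s},\qquad J_1=\frac1{4+s},\qquad J_{l+2}=\frac{2-l+s}{l+5+s}\,J_l .
\]
Moreover
\[
c_l=(l-1-s)(l+1-s)(l+3-s)(l-2+s)(l+s)(l+2+s).
\]
It follows that
\begin{gather*}
\Upsilon_0=1+\frac3s,\qquad\Upsilon_1=\frac{(2+s)(4+s)}{s(3+s)}=1+\frac{8/3}s+\frac{1/3}{3+s},\\
\Upsilon_2=\frac{(1+s)(3+s)(5+s)}{s(2+s)(4+s)}=1+\frac{15/8}s+\frac{3/4}{2+s}+\frac{3/8}{4+s},\\
\Upsilon_3(s)=\Upsilon_2(s+1),\qquad\Upsilon_{l+2}=\frac{(l+5+s)(l-1-s)}{(l+4+s)(l-2-s)}\,\Upsilon_l .
\end{gather*}
We shall twice use the following consequence of the Cauchy--Schwarz inequality, valid for $a>b>0$ and $A>B>0$:
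\begin{equation}\label{CS}
\frac A{a+y^2}-\frac B{b+y^2}\le\frac{(\sqrt A-\sqrt B)^2}{a-b}.
\end{equation}

\subsection{Degrees $0$, $1$ and $2$}
The products $\Upsilon_lJ_l$ are respectively
\[
\frac1s,\qquad\frac{2/3}s+\frac{1/3}{3+s},\qquad\frac{1/4}s+\frac{3/4}{4+s}.
\]
Their real parts are nonnegative and their imaginary parts lie in $[-1/y,0]$. Since $\sin(y\log(1/\beta))$ is negative only when $y>\pi/\log(1/\beta)$, we get
\[
\re\big(\Upsilon_l\gamma_l^{(2)}\big)\le2\re(\Upsilon_lJ_l)+0.07 .
\]

Write $\gamma_l^{(1)}=\gamma_l^\infty-R_l$, where $\gamma_l^\infty$ and $R_l$ are the integrals in \eqref{gains} taken over $(0,1)$ and $(0,q)$. Partial fractions give
\[
\re(\Upsilon_0\gamma_0^\infty)=0,\qquad\re(\Upsilon_1\gamma_1^\infty)=\frac{2\pi_3}{3p^2},\qquad\re(\Upsilon_2\gamma_2^\infty)=\frac{3q\pi_2+\frac32\pi_4}{p^3}.
\]
On $(0,q)$ we have $0\le\rho^2P_l\big((\rho^2+q)/(p\rho)\big)\le\frac32q^2$. Also $|\re\Upsilon_l|\le\frac32$ and $|y\im\Upsilon_l|\le3$. Hence
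\[
|\re(\Upsilon_lR_l)|\le\frac{3q^3}{1-q^2}\Big(\frac32+3+3\log\frac1q\Big)\le0.04 .
\]
Collecting terms, and using \eqref{CS} for $l=2$,
\[
\mathcal R_0\ge0.89,\qquad\mathcal R_1\ge0.89-\pi_3\ge0.55,\qquad\mathcal R_2\ge0.89+\frac{0.9}{4+y^2}-\frac{10.5}{16+y^2}\ge0.45 .
\]

\subsection{Degree $3$}
Put $\Delta=p^3(1-q^2)\ge1$ and $B=3(1-3q+q^2)$. Expanding $P_3$, we find
\[
\gamma_3^{(1)}=\frac1\Delta\Big(\frac5{6+s}-\frac B{4+s}-\frac{qB}{2+s}\Big)+R_3,\qquad|R_3|\le5q^3\log\frac1q+2q^3\le0.014 .
\]
By partial fractions, the real part of $\Upsilon_3(\gamma_3^{(1)}-R_3)$ is
\[
\frac1\Delta\Big(\frac{15(8q^2-3q^3)}8\,\pi_1+\frac{5-3\beta B}4\,\pi_3+\frac{24-24q+3q^3}8\,\pi_5\Big)\le0.15\,\pi_1+3\pi_5 .
\]
Furthermore $|\Upsilon_3|\le3.2$, and
\[
|\Upsilon_3\gamma_3^{(2)}|\le\frac{2|2+s|}{|3+s|\,|5+s|}\le\frac2{\sqrt5+\sqrt{21}}\le0.3 .
\]
By \eqref{CS},
\[
\mathcal R_3\ge1-0.3-0.05+\frac{1.7}{1+y^2}-\frac{13.125}{25+y^2}\ge0.42 .
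\]

\subsection{Degrees $l\ge4$}
We have $|\Upsilon_2|\ge1$ and $|\Upsilon_3|\ge1$, so the recursion gives $|\Upsilon_l|\ge1$. Pairing the factors of $c_l$,
\[
|\arg\Upsilon_l|=\sum_{n\in\{l-2,\,l,\,l+2\}}\arctan\frac y{y^2+n(n+1)}\le\frac12\Big(\frac1{\sqrt6}+\frac1{\sqrt{20}}+\frac1{\sqrt{42}}\Big)<0.394 .
\]
Hence $\re\Upsilon_l\ge0.923\,|\Upsilon_l|$.

Next, $|J_{l+2}|\le|J_l|$, while
\[
|J_4|^2\le\frac{y^2}{(25+y^2)(49+y^2)}\le\frac1{144},\qquad|J_5|^2\le\frac{1+y^2}{(36+y^2)(64+y^2)}\le\frac1{144}.
\]
Thus $|\gamma_l^{(2)}|\le\beta/6$.

For $\gamma_l^{(1)}$ we use Bernstein's inequality in its sharp form \cite{Lo}:
\[
\sqrt{\sin\vartheta}\;|P_l(\cos\vartheta)|\le\sqrt{\frac2{\pi(l+1/2)}} .
\]
Substitute $\rho^2=1-(1-q^2)w$ in \eqref{gains}. The angle with $\cos\vartheta=(\rho^2+q)/(p\rho)$ satisfies $\rho\sin\vartheta=\beta\sqrt{w(1-w)}$. By concavity, $\rho^{3/2}\le(1-w)^{3/4}+\frac34q^2w(1-w)^{-1/4}$. Therefore
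\[
|\gamma_l^{(1)}|\le\sqrt{\frac4{9\pi\beta}}\int_0^1\frac{\rho^{3/2}\dd w}{(w(1-w))^{1/4}}\le\sqrt{\frac4{9\pi\beta}}\Big(\mathrm B\big(\tfrac34,\tfrac32\big)+\tfrac34q^2\,\mathrm B\big(\tfrac74,\tfrac12\big)\Big)\le\frac{0.365}{\sqrt\beta},
\]
since the two values of the Beta function are less than $0.959$ and $1.44$.

The function $0.365\,\beta^{-1/2}+\beta/6$ is convex, and it is at most $0.535$ at $\beta=0.9$ and at $\beta=1$. Hence
\[
\mathcal R_l\ge|\Upsilon_l|\,(0.923-0.535)>\theta,
\]
which completes the proof of \eqref{symbol}. \qed

\end{document}
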